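\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Sharper Sparsity Bounds for Johnson-Lindenstrauss Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We improve both the lower and the upper bound on the number $s$ of non-zero
entries per column in a matrix that preserves the distances among $n$ points up
to $1\pm\eps$. First, we give an explicit set of $n$ points for which every such
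matrix with $m=O(\eps^{-2}\log n)$ rows has
$$ s=\Omega\left(\frac{\log n}{\eps\sqrt{\log(1/\eps)}}\right), $$
provided $m\le n^{0.99}$. The previous bound was
$\Omega(\eps^{-1}\log n/\log(1/\eps))$ [Nelson-Nguyen, STOC 2013]. Our bound is
one point on a tradeoff between $s$ and $m$ that holds for all $m$ up to a
constant fraction of $n$.

Second, we show that the exponent $1/2$ on $\log(1/\eps)$ is the best possible.
When $\eps$ is polynomially small in $n$, a distribution based on Reed-Solomon
codes achieves $m=O(\eps^{-2}\log n)$ and $s=O(\eps^{-1}\sqrt{\log n})$, improving
on the $O(\eps^{-1}\log n)$ of [Kane-Nelson, JACM 2014]. More generally, for every
sufficiently small $\eps$ and $C\eps^{-2}\log^3 n/\log^2(1/\eps)\le m\le n^{0.99}$,
the optimal sparsity is
$$ \Theta\left(\frac{\log n}{\eps\sqrt{\log(m/\log n)\cdot\log(\eps^2m/\log n)}}\right). $$

Third, we show that for $m$ at most a small constant times $n$, using
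$m=o(\eps^{-2}\log n)$ rows forces $s\ge n^{1-o(1)}$. Thus the recent improvement
in target dimension of [Jain, 2026] cannot be realized by sparse matrices.
\end{abstract}

\section{Introduction}

Many algorithms for high-dimensional data begin by multiplying their input by a
matrix with few rows. If that matrix has $s$ non-zero entries per column, then the
multiplication costs $O(s)$ operations for each non-zero input coordinate, and a
coordinate update in a data stream costs the same. It is therefore natural to ask
how small $s$ can be. For the Johnson-Lindenstrauss (JL) lemma, the best upper and
lower bounds have differed by a factor of $\log(1/\eps)$ since 2012. We show that
neither bound is tight in general, and that over a wide range of parameters the
answer is their geometric mean.

This paper has three contributions: a lower bound, a construction that matches it,
and a much larger lower bound for matrices with unusually few rows. We describe
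them in Sections~\ref{sec:intro-lb}, \ref{sec:intro-ub} and~\ref{sec:intro-few}.

\subsection{Lower bounds on sparsity}\label{sec:intro-lb}

\begin{definition}
A matrix $A\in\R^{m\times d}$ is an {\em $\eps$-JL matrix} for $X\subset\R^d$ if for
all $x,y\in X$,
$$(1-\eps)\|x-y\|_2^2\le\|Ax-Ay\|_2^2\le(1+\eps)\|x-y\|_2^2 .$$
We write $s(n,m,\eps)$ for the least $s$ such that every set of at most $n$ points,
in any dimension $d$, has an $\eps$-JL matrix with $m$ rows and at most $s$ non-zero
entries per column. If there is no such $s$, then $s(n,m,\eps)=\infty$.
\end{definition}

The JL lemma \cite{JL84} says that $s(n,m,\eps)$ is finite for some
$m=O(\eps^{-2}\log n)$. Following work including \cite{Ach03,DKS10}, Kane and Nelson
\cite{KN14} showed that sparsity $O(\eps^{-1}\log n)$ suffices with this many rows.
Cohen \cite{Coh16} showed how to use additional rows to reduce the sparsity further.
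In the other direction, Nelson and Nguyen \cite{NN13} proved a lower bound for the
set $\{0,e_1,\ldots,e_n\}$. For $C\eps^{-2}\log n\le m\le cn/\log(1/\eps)$ these
results read\footnote{We use $c$ and $C$ for sufficiently small and sufficiently
large positive absolute constants, which may differ between occurrences. We write
$[d]=\{1,\ldots,d\}$.}
\begin{equation}\label{eq:old}
\Omega\left(\frac{\log n}{\eps\log(m/\log n)}\right)\ \le\ s(n,m,\eps)\ \le\
O\left(\frac{\log n}{\eps\log(\eps^2m/\log n)}\right).
\end{equation}
The two sides are furthest apart at $m=\Theta(\eps^{-2}\log n)$, where their ratio is
$\Theta(\log(1/\eps))$.

The closest later work is by H{\o}gsgaard, Kamma, Larsen, Nelson and Schwiegelshohn
\cite{HKLNS24}. They proved the lower bound in \eqref{eq:old} for point sets of
dimension $d\ll n$. For $m=\Theta(\eps^{-2}\log n)$ they also showed that it is
attained when $\log d\le\log n/\log^3(1/\eps)$. With $d$ unrestricted,
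\eqref{eq:old} has to our knowledge remained the state of the art.

\paragraph{Our Contribution I:} For every sufficiently small $\eps$ and every
$m\le cn$, we show that with $L=\ln(n/m)$,
\begin{equation}\label{eq:main}
s(n,m,\eps)=\Omega\left(\frac1\eps
\sqrt{\left(1+\frac{L}{\ln(2+m/L)}\right)\left(1+\frac{L}{\ln(2+\eps^2m/L)}\right)}\right).
\end{equation}
For $m\le n^{0.99}$ this is the geometric mean of the two sides of \eqref{eq:old}. If
also $m=O(\eps^{-2}\log n)$, it is $\Omega(\eps^{-1}\log n/\sqrt{\log(1/\eps)})$. Up to
constants \eqref{eq:main} is never weaker than the bound of \cite{NN13}, and it
removes the restriction $m=O(n/\log(1/\eps))$ from that bound.

\bigskip

A new point set is needed for this improvement. Embedding $\{0,e_1,\ldots,e_n\}$
asks only that the columns be {\em incoherent}, meaning that their pairwise inner
products are $O(\eps)$. When $\eps=n^{-\Omega(1)}$, Reed-Solomon codes give
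incoherent matrices with $m=O(\eps^{-2})$ and $s=O(1/\eps)$ \cite{KS64,DeV07,Alo09},
so the bound of \cite{NN13} is tight for its own instance. We add normalized
indicator vectors of small sets to the standard basis. Such vectors also appear in
the hard instances of \cite{LN17,HKLNS24}, with a single set size. We use all sizes
up to about $L$. This forces the inner product of a random pair of distinct columns
to be {\em subgaussian at scale $\eps/\sqrt L$}, which is much more than incoherence.

We then show that sparse vectors cannot have such light tails. As in
\cite{NN13,HKLNS24}, we look at columns that have large entries of the same signs in
the same $k$ rows. Those papers use the pigeonhole principle to find one large group
of such columns. We need to know what fraction of all pairs are correlated in this
way. We obtain this from a second moment estimate, which in turn follows from the
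subgaussian tail itself.

\subsection{Sparser embeddings}\label{sec:intro-ub}

In the distributions behind the upper bound in \eqref{eq:old}, the non-zero entries
of a column are placed uniformly at random, either among all rows or within blocks.
A better analysis will not help: \cite{KN14} showed that their distributions need
$s=\Omega(\eps^{-1}\log n)$, and Jagadeesan \cite{Jag19} showed that Cohen's tradeoff
is essentially tight for uniformly random supports.

\paragraph{Our Contribution II:} For $C\eps^{-2}\log^3n/\log^2(1/\eps)\le m\le n$ we
give a distribution, independent of the point set, showing that
$$ s(n,m,\eps)=O\left(\frac{\log n}{\eps\sqrt{\log(m/\log n)\cdot\log(\eps^2m/\log n)}}\right).$$
This matches \eqref{eq:main} whenever $m\le n^{0.99}$. In particular, if
$n^{-0.49}\le\eps\le n^{-0.01}$, then the optimal sparsity with
$\lceil C\eps^{-2}\log n\rceil$ rows is $\Theta(\eps^{-1}\sqrt{\log n})$. The previous
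bounds in this case were $\Omega(\eps^{-1})$ and $O(\eps^{-1}\log n)$.

\bigskip

The support of each column is a random codeword of a randomly punctured Reed-Solomon
code, and the signs are independent. Matrices whose supports come from a code were
already studied in \cite{KN14}, and we follow \cite{HKLNS24} in treating the large
and small coordinates of the input separately. Our gain comes from the fact that two
distinct polynomials of degree less than $k$ never agree in $k$ places. This cuts off
the tail of the number of collisions between two columns.

\subsection{Embeddings with very few rows}\label{sec:intro-few}

The optimal target dimension for $n$ points is
$\Theta(\min\{n,\eps^{-2}\log(2+\eps^2n)\})$. The lower bound is from
\cite{LN17,AK17}, and Jain \cite{Jai26} recently attained it with a linear map. This
dimension is $o(\eps^{-2}\log n)$ when $\eps=n^{-1/2+o(1)}$. The sparse constructions
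above do not apply with so few rows, and the lower bound of \cite{NN13} is only
$\Omega(1/\eps)$, which is about $\sqrt n$.

\paragraph{Our Contribution III:} For every sufficiently small $\eps$ and every
$m\le cn$, we show that
$$s(n,m,\eps)=\Omega\left(ne^{-C\eps^2m}/\log n\right).$$
So $m=o(\eps^{-2}\log n)$ forces $s\ge n^{1-o(1)}$, a nearly quadratic improvement.
For example, let $\eps=(\log n)/\sqrt n$. With $O(n/\log n)$ rows, sparsity
$O(\sqrt n)$ suffices by \cite{KN14}. With the optimal $\Theta(n\log\log n/\log^2n)$
rows, the sparsity must be $n/(\log n)^{O(1)}$.

\subsection{Organization}

Section~\ref{sec:lb} proves \eqref{eq:main}, and Section~\ref{sec:ub} analyzes the
Reed-Solomon construction. Section~\ref{sec:few} treats matrices with very few rows.
Section~\ref{sec:future} describes the parameters for which a gap remains.

\section{JL Sparsity Lower Bound}\label{sec:lb}

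Given unit vectors $v_1,\ldots,v_d\in\R^m$, let $I,J$ be independent and uniform in
$[d]$, and set
$$Y=\ip{v_I,v_J}\cdot\one[I\ne J].$$
We call the vectors {\em $(\alpha,\sigma)$-incoherent} if $|Y|\le\alpha$ always and
$\E e^{Y^2/\sigma^2}\le2$. A vector is {\em $s$-sparse} if it has at most $s$ non-zero
entries.

In Section~\ref{sec:instance} we construct a point set that forces this kind of
incoherence. In Section~\ref{sec:weak} we derive a first bound on $s$, which needs
only $d\ge16m$. In Section~\ref{sec:strong} we strengthen it when $d$ is much larger
than $m$.

\subsection{The point set}\label{sec:instance}

\begin{lemma}\label{lem:instance}
Let $\ell\ge1$ and $d\ge2e^\ell$ be integers. There is a set $X\subset\R^d$ with
$|X|\le de^{4\ell}$ such that for every $0<\eps\le1/2$, the columns of any $\eps$-JL
matrix for $X$, scaled to unit length, are $(4\eps,\sigma)$-incoherent with
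$\sigma^2=160\eps^2/\ell$.
\end{lemma}
\begin{proof}
For $b\in[\ell]$ let $g_b=\lceil be^{\ell/b}\rceil$. The function
$b\mapsto be^{\ell/b}$ is decreasing on $[1,\ell]$, so $g_b\le2be^{\ell/b}\le d$.
Partition $[d]$ into $\lceil d/g_b\rceil$ groups of size at most $g_b$. Let
$\mathcal F_b$ consist of the $b$-element sets that lie inside a single group. Define
$$X=\{0\}\cup\left\{\frac1{\sqrt b}\sum_{j\in T}e_j\ :\ b\in[\ell],\ T\in\mathcal F_b\right\}.$$
The case $b=1$ contributes $e_1,\ldots,e_d$. We have
$|\mathcal F_b|\le d(eg_b/b)^b\le d(2e)^be^\ell\le de^{3\ell}$, and hence
$|X|\le(1+\ell)de^{3\ell}\le de^{4\ell}$.

Let $A$ be an $\eps$-JL matrix for $X$, and let $v_i=Ae_i/\|Ae_i\|_2$. If $x,y\in X$
are orthogonal unit vectors, then the identity
$2\ip{Ax,Ay}=\|Ax\|_2^2+\|Ay\|_2^2-\|Ax-Ay\|_2^2$ gives $|\ip{Ax,Ay}|\le2\eps$. Since
$\|Ae_i\|_2^2\ge1/2$ for all $i$, it follows that $|Y|\le4\eps$.

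Fix $i\in[d]$ and $b\in[\ell]$, and let
$N=\{j\ne i:\ip{v_i,v_j}>4\eps/\sqrt b\}$. If $N$ contained some $T\in\mathcal F_b$,
then $x=e_i$ and $y=b^{-1/2}\sum_{j\in T}e_j$ would have $\ip{Ax,Ay}>2\eps$, which is
impossible. So $N$ has fewer than $b$ elements in each group, and
$|N|\le b\cdot2d/g_b\le2de^{-\ell/b}$. The same holds for negative inner products.
Writing $U=\ell Y^2/(16\eps^2)$, we have shown that
$$U\le\ell\qquad\text{and}\qquad\Pr(U>\ell/b)\le4e^{-\ell/b}\quad\text{for all }b\in[\ell].$$
For $1\le u\le\ell$, the choice $b=\lceil\ell/u\rceil$ has $u/2\le\ell/b\le u$, so
$\Pr(U>u)\le4e^{-u/2}$. This inequality also holds trivially for $0\le u<1$ and for
$u>\ell$. Therefore
$$\E e^{Y^2/\sigma^2}=\E e^{U/10}\le1+\int_0^\infty\frac{e^{u/10}}{10}\cdot4e^{-u/2}\,du=2 .$$
\end{proof}

\subsection{A first bound}\label{sec:weak}

The Welch bound \cite{Wel74} gives $\E Y^2=\Omega(1/m)$ for any $d\ge2m$ unit vectors.
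For sparse vectors, we show that such a bound survives the removal of all inner
products smaller than about $1/s$.

\begin{lemma}\label{lem:welch}
If $v_1,\ldots,v_d\in\R^m$ are $s$-sparse unit vectors and $d\ge16m$, then
$$\E\left(Y^2\cdot\one[|Y|>1/(8s)]\right)\ge\frac1{16m}.$$
\end{lemma}
\begin{proof}
Let $V$ be the matrix with columns $v_i$. Let $W_r$ be the squared norm of its $r$th
row, and $N_r$ the number of non-zero entries in that row. Set
$R=\{r:N_r\le2sW_r\}$. Since $\sum_rW_r=d$ and
$\sum_{r\notin R}W_r\le\sum_rN_r/(2s)\le d/2$, we have $\sum_{r\in R}W_r\ge d/2$.

Let $V_R$ consist of the rows of $V$ in $R$. Put $G=V^TV$, $\tilde G=V_R^TV_R$ and
$Q=\sum_{i,j}\tilde G_{ij}G_{ij}$. Then
$$Q=\|V_RV^T\|_F^2\ \ge\ \|V_RV_R^T\|_F^2=\|\tilde G\|_F^2\ \ge\ \sum_{r\in R}W_r^2\ \ge\
\frac{d^2}{4m}\ \ge\ 4d .$$
The terms of $Q$ with $i=j$ sum to at most $d\le Q/4$. By Cauchy-Schwarz in each row,
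$$\sum_{i,j}|\tilde G_{ij}|\le\sum_{r\in R}\Big(\sum_i|V_{ri}|\Big)^2
\le\sum_{r\in R}N_rW_r\le2s\sum_{r\in R}W_r^2\le2sQ .$$
So the terms with $|G_{ij}|\le1/(8s)$ also sum to at most $Q/4$. Let $P$ be the set of
remaining pairs $(i,j)$. Then
$$Q/2\le\sum_{(i,j)\in P}\tilde G_{ij}G_{ij}\le\sqrt Q\cdot\Big(\sum_{(i,j)\in P}G_{ij}^2\Big)^{1/2}.$$
Thus $\sum_{(i,j)\in P}G_{ij}^2\ge Q/4\ge d^2/(16m)$. Dividing by $d^2$ gives the lemma.
\end{proof}

\begin{corollary}\label{cor:weak}
Suppose $v_1,\ldots,v_d\in\R^m$ are $s$-sparse and $(\alpha,\sigma)$-incoherent, and
$d\ge16m$. Then
$$s>\frac1{8\alpha},\qquad \sigma^2m\ge\frac1{64},\qquad
s=\Omega\left(\frac1{\sigma\sqrt{\ln(2+\sigma^2m)}}\right).$$
\end{corollary}
\begin{proof}
Let $y=1/(8s)$. By Lemma~\ref{lem:welch} the event $|Y|>y$ has positive probability,
which is the first claim. Next,
$$Y^2\cdot\one[|Y|>y]\le2\sigma^2e^{Y^2/(2\sigma^2)}\cdot e^{(Y^2-y^2)/(2\sigma^2)} .$$
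Taking expectations gives $1/(16m)\le4\sigma^2e^{-y^2/(2\sigma^2)}$, that is,
$y^2\le2\sigma^2\ln(64\sigma^2m)$. The other two claims follow.
\end{proof}

The first claim was proved in \cite{NN13}, with a different constant, under the
stronger assumption $d=\Omega(m\log(1/\alpha))$. That assumption is the source of the
restriction on $m$ in their theorem.

\subsection{The full bound}\label{sec:strong}

We now gain a factor of $\sqrt k$ when $d$ is about $(m/k)^{2k}$. The idea is to
reweight pairs of vectors in favor of those that share $k$ large entries. Under the
new weights the average inner product is $\Omega(k/s)$. On the other hand, the weights
have a bounded second moment, which limits how far they can move the mean of a
subgaussian variable.

\begin{lemma}\label{lem:core}
Suppose $v_1,\ldots,v_d\in\R^m$ are $s$-sparse and $(1/32,\sigma)$-incoherent. If
$k\in[m]$ satisfies $d\ge(100m/k)^{2k}$, then
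$$s=\Omega\left(\frac{\sqrt k}{\sigma\sqrt{\ln(2+\sigma^2m)}}\right).$$
\end{lemma}
\begin{proof}
We may assume $s\le m$. Since $d\ge100^{2k}m/k\ge16m$, Corollary~\ref{cor:weak} gives
$\sigma^2\ge1/(64m)$. Write $v=v_I$ and $w=v_J$; these vectors are independent and
identically distributed.

A {\em pattern} $\tau=(T,\zeta)$ is a set $T\subseteq[m]$ of size $k$ together with
signs $\zeta\in\{-1,1\}^T$. Define
$$\phi_\tau(x)=\prod_{r\in T}x(r)^2\cdot\one\left[\zeta_r\,x(r)\ge1/\sqrt{2s}\right],
\qquad K=\sum_\tau\phi_\tau(v)\phi_\tau(w),$$
where $x(r)$ is the $r$th coordinate of $x$. Our weight will be $f=K/\E K$.

\paragraph{Step 1 (the mean of $K$):} Call $v_i$ {\em peaked} if the squares of some
$k$ of its coordinates sum to at least $1/4$. For each $T$ of size $k$, fix a $1$-net
of the unit sphere of $\R^T$ with at most $3^k$ points. Unit vectors at distance at
most $1$ have inner product at least $1/2$. So each peaked $v_i$ has
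$\ip{v_i,u}\ge1/4$ for some net point $u$. If $N$ of the vectors share the same $u$,
then the squared norm of their sum is at least $N^2/16$ and at most $N+N^2/32$, whence
$N\le32$. The number of peaked vectors is therefore at most $32(3em/k)^k\le d/2$.

Let $x=v_i$ be a vector that is not peaked, and put
$p_r=x(r)^2\cdot\one[x(r)^2\ge1/(2s)]$. By sparsity $\sum_rp_r\ge1/2$, and this sum
stays at least $1/4$ after any $k$ terms are deleted. Summing over distinct
$r_1,\ldots,r_k$ one index at a time gives
$$k!\sum_\tau\phi_\tau(x)=\sum_{r_1,\ldots,r_k\text{ distinct}}p_{r_1}\cdots p_{r_k}\ge4^{-k}.$$
There are at most $(2m)^k/k!$ patterns, so by Cauchy-Schwarz
\begin{equation}\label{eq:mean}
\E K=\sum_\tau(\E\phi_\tau(v))^2\ge\frac{k!}{(2m)^k}\left(\frac{4^{-k}}{2\cdot k!}\right)^2
\ge\frac1{k!\,(128m)^k}.
\end{equation}

\paragraph{Step 2 (the second moment of $K$):} Let $z_r=v(r)w(r)$. Every monomial in
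the $z_r$ has nonnegative expectation, because
$\E\prod_rz_r^{a_r}=(\E\prod_rv(r)^{a_r})^2$. For each $T$ there is at most one $\zeta$
with $\phi_{(T,\zeta)}(v)\ne0$, so
$$0\le K\le S,\qquad\text{where }S=\sum_{|T|=k}\ \prod_{r\in T}z_r^2 .$$
Each monomial of $S^2$ has $j$ exponents equal to $4$ and $2k-2j$ exponents equal to
$2$, for some $0\le j\le k$. Its coefficient in $S^2$ is $\binom{2k-2j}{k-j}\le4^k$.
Its coefficient in $\ip{v,w}^{4k}=(\sum_rz_r)^{4k}$ is
$(4k)!/(24^j4^{k-j})\ge(4k)!/24^k$. Comparing expectations monomial by monomial,
$$\E K^2\le\E S^2\le\frac{96^k}{(4k)!}\,\E\ip{v,w}^{4k}
=\frac{96^k}{(4k)!}\left(\frac1d+\E Y^{4k}\right).$$
From $\E e^{Y^2/\sigma^2}\le2$ we get $\E Y^{4k}\le2\,(2k)!\,\sigma^{4k}$. Also
$(2k)!\,\sigma^{4k}\ge(k/(32em))^{2k}\ge1/d$. Using \eqref{eq:mean} and
$(2k)!\,(k!)^2\le(4k)!$, we conclude that
\begin{equation}\label{eq:second}
\E f^2\le3\cdot96^k\,(128\sigma^2m)^{2k}.
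\end{equation}

\paragraph{Step 3 (the weighted inner product):} For $\tau=(T,\zeta)$ and $r\in T$,
the $r$th coordinate of the vector $\E(\phi_\tau(v)v)$ has magnitude at least
$\E\phi_\tau(v)/\sqrt{2s}$. Hence
$$\E(K\ip{v,w})=\sum_\tau\|\E(\phi_\tau(v)v)\|_2^2\ge\frac k{2s}\,\E K .$$
We must remove the contribution of the event $I=J$. For a unit vector $x$ we have
$\sum_\tau\phi_\tau(x)\le1/k!$, and $\phi_\tau(x)\le k^{-k}$ by the AM-GM inequality.
So $K\le k^{-k}/k!$, and by \eqref{eq:mean}
$$\E(f\cdot\one[I=J])\le\frac{(128m/k)^k}{d}\le\left(\frac{128k}{10^4m}\right)^k
\le\frac k{4m}\le\frac k{4s}.$$
It follows that $\E(fY)\ge k/(4s)$.

\medskip

To finish, note that $f\ge0$ and $\E f=1$. Jensen's inequality with respect to the
density $f$, followed by Cauchy-Schwarz, gives
$$\exp\left(\frac{k^2}{32s^2\sigma^2}\right)\le\E\left(fe^{Y^2/(2\sigma^2)}\right)\le\sqrt{2\,\E f^2}.$$
By \eqref{eq:second}, the logarithm of the right side is $O(k\ln(2+\sigma^2m))$.
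Solving for $s$ proves the lemma.
\end{proof}

\begin{theorem}\label{thm:main}
Let $0<\eps\le1/128$ and $1\le m\le cn$, and put $L=\ln(n/m)$. There is a set $X$ of at
most $n$ points such that, if an $\eps$-JL matrix for $X$ has $m$ rows and $s$-sparse
columns, then
$$s=\Omega\left(\frac1\eps
\sqrt{\left(1+\frac{L}{\ln(2+m/L)}\right)\left(1+\frac{L}{\ln(2+\eps^2m/L)}\right)}\right).$$
\end{theorem}
\begin{proof}
Let $d=\lfloor\sqrt{nm}\rfloor=\lfloor me^{L/2}\rfloor$ and $\ell=\lfloor L/8\rfloor$.
Since $L$ exceeds a large constant, we have $\ell\ge L/16$ and
$d\ge\max\{16m,2e^\ell,e^{L/4}\}$. Also $de^{4\ell}\le n$. Take $X$ from
Lemma~\ref{lem:instance}. The normalized columns of the matrix are $s$-sparse and
$(4\eps,\sigma)$-incoherent, with $\sigma^2=\Theta(\eps^2/L)$.

Write $\Lambda=\ln(2+m/L)$ and $\Lambda'=\ln(2+\eps^2m/L)$, so that
$\ln(2+\sigma^2m)=\Theta(\Lambda')$. Corollary~\ref{cor:weak} yields
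\begin{equation}\label{eq:weak}
s=\Omega\left(\eps^{-1}\sqrt{1+L/\Lambda'}\right)\qquad\text{and}\qquad m=\Omega(\eps^{-2}L).
\end{equation}
Let $C_1$ be a large constant. If $L/\Lambda<C_1$, then the first bound proves the
theorem.

Otherwise set $k=\lfloor L/(C_1\Lambda)\rfloor\ge L/(2C_1\Lambda)$. The second bound in
\eqref{eq:weak} gives $k\le m$. Moreover
$$\ln(100m/k)\le\ln(200C_1)+\ln\Lambda+\ln(m/L)\le4\Lambda\ln(200C_1),$$
so $2k\ln(100m/k)\le8L\ln(200C_1)/C_1\le L/4\le\ln d$. Thus Lemma~\ref{lem:core}
applies, and it gives $s=\Omega(\eps^{-1}L/\sqrt{\Lambda\Lambda'})$. This is the
desired bound, because $L/\Lambda'\ge L/\Lambda\ge1$.
\end{proof}

\begin{corollary}\label{cor:main}
Fix $\gamma>0$. If $\eps\le1/128$, $m=O(\eps^{-2}\log n)$, $m\le n^{1-\gamma}$ and $n$
is large enough, then $s(n,m,\eps)=\Omega(\eps^{-1}\log n/\sqrt{\log(1/\eps)})$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} also holds when $s$ is the {\em average} number of non-zero
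entries in a column. At least half of the columns are then $2s$-sparse. Restricting to
those columns increases $\E e^{Y^2/\sigma^2}$ by a factor of at most $4$, so they are
$(4\eps,\sqrt3\sigma)$-incoherent by Jensen's inequality. The proof then goes through
for these columns.
\end{remark}

\section{JL Sparsity Upper Bound}\label{sec:ub}

Let $s\le q$ be powers of two, and let $k$ be an even integer with $4\le k\le q$. Fix
a partition of the field $\F_q$ into $s$ parts of size $q/s$. Make the following
choices uniformly and independently:
\begin{itemize}
\item for each $t\in[s]$, a point $a_t$ in the $t$th part;
\item for each $i\in[d]$, a polynomial $h_i$ over $\F_q$ of degree less than $k$;
\item for each $t\in[s]$ and $i\in[d]$, a sign $\xi_{t,i}\in\{-1,1\}$.
\end{itemize}
The matrix $A$ has $sq$ rows, indexed by $(t,y)\in[s]\times\F_q$, and entries
$$A_{(t,y),i}=\xi_{t,i}\cdot\one[h_i(a_t)=y]/\sqrt s .$$
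Each column has exactly $s$ non-zero entries. The points $a_t$ are distinct. The
vectors $(h_i(a))_{i\in[d]}$, for $a\in\F_q$, are uniform in $\F_q^d$ and $k$-wise
independent.

We use three known results.

\begin{theorem}[Hanson-Wright \cite{HW71,RV13}]\label{thm:hw}
Let $M$ be a real symmetric matrix with zero diagonal and operator norm $\|M\|$, and
let $\xi$ be a vector of independent uniform signs. For all $p\ge1$,
$$\Pr\left(|\xi^TM\xi|>C(\sqrt p\,\|M\|_F+p\,\|M\|)\right)\le2e^{-p}.$$
\end{theorem}

\begin{theorem}[Bellare-Rompel \cite{BR94}]\label{thm:br}
Let $k\ge4$ be even, and let $Z$ be a sum of $k$-wise independent random variables in
$[0,1]$, with $\E Z=\nu$. For all $\Delta>0$,
$$\Pr(|Z-\nu|\ge\Delta)\le8\left((k\nu+k^2)/\Delta^2\right)^{k/2}.$$
\end{theorem}

\begin{theorem}[Cohen \cite{Coh16}; see also \cite{Jag19}]\label{thm:cohen}
Let $0<\eps,\delta<1/2$ and $2<B\le1/\delta$. For every $d$ there is a random matrix
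$\Pi$ with $d$ columns, $O(B\eps^{-2}\log(1/\delta))$ rows and
$O(\eps^{-1}\log_B(1/\delta))$ non-zero entries per column, such that
$\Pr(|\|\Pi x\|_2^2-1|>\eps)\le\delta$ for each unit vector $x$.
\end{theorem}

For the next two lemmas, let $p\ge1$, let $q$ exceed a large constant, and assume
\begin{equation}\label{eq:params}
k\ln q\ge128p,\qquad \max\{k,p\}\le q^{1/64}.
\end{equation}
Put $\theta=s/q$ and $\beta=\ln(e/\theta)$. Fix a unit vector $x\in\R^d$, and let
$H=\{i:x_i^2>q^{-1/8}\}$, so that $|H|\le q^{1/8}$. We have
\begin{equation}\label{eq:error}
s\left(\|Ax\|_2^2-1\right)=\sum_{t=1}^s\sum_{i\ne j}
\one[h_i(a_t)=h_j(a_t)]\,\xi_{t,i}\xi_{t,j}x_ix_j=Z_1+Z_2,
\end{equation}
where $Z_1$ collects the terms with $i,j\in H$ and $Z_2$ collects the rest.

\begin{lemma}\label{lem:head}
With probability $1-O(e^{-p})$ we have $|Z_1|\le2k+4\sqrt{kp/\beta}$.
\end{lemma}
\begin{proof}
For $a\in\F_q$ let $D_a=|H|-|\{h_i(a):i\in H\}|$, and call $a$ {\em crowded} if
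$D_a\ge2$. We first show that, with probability $1-O(e^{-p})$,
\begin{equation}\label{eq:good}
\text{the $h_i$ for $i\in H$ are distinct,}\qquad\text{and}\qquad\sum_{a\text{ crowded}}D_a<2k .
\end{equation}
The first condition fails with probability at most $|H|^2q^{-k}\le e^{-p}$.

For the second, reveal the values $h_i(a)$ for $i\in H$ in order. Then $D_a$ counts
the values that repeat an earlier one, so
$\Pr(D_a\ge j)\le|H|^j(|H|/q)^j\le q^{-3j/4}$. The variables
$\psi_a=q^{D_a/4}\cdot\one[D_a\ge2]$ are $k$-wise independent, and
$\E\psi_a\le\sum_{j\ge2}q^{-j/2}\le2/q$. If the second condition fails, then some set
$S$ of at most $k$ crowded points has $\sum_{a\in S}D_a\ge2k$, and hence
$\prod_{a\in S}\psi_a\ge q^{k/2}$. By Markov's inequality and a union bound over $S$,
this has probability at most
$$q^{-k/2}\sum_{r\le k}\binom qr(2/q)^r\le e^2q^{-k/2}=O(e^{-p}).$$

Now fix polynomials satisfying \eqref{eq:good}. For a given $t$, split $H$ into
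nonempty classes according to the value of $h_i(a_t)$. A class $T$ contributes at most
$\|x_T\|_1^2-\|x_T\|_2^2\le|T|-1$ to $Z_1$ in absolute value. So the index $t$
contributes at most $D_{a_t}$. As the $a_t$ are distinct, the indices $t$ with $a_t$
crowded contribute at most $2k$ in total.

If $D_a=1$, then exactly one pair $\{i,j\}\subseteq H$ has $h_i(a)=h_j(a)$, and we set
$w_a=2|x_ix_j|$. For all other $a$ set $w_a=0$. Distinct polynomials of degree less
than $k$ agree at fewer than $k$ points, so
$$\sum_{a\in\F_q}w_a^2\le4k\sum_{i<j}x_i^2x_j^2\le2k .$$
The remaining part of $Z_1$ is distributed as $W=\sum_t\eta_tw_{a_t}$, where the
$\eta_t$ are independent uniform signs.

We use the following inequality, which is of the type studied in \cite{KS98}:
\begin{equation}\label{eq:cosh}
1+\theta(\cosh y-1)\le e^{2y^2/\beta}\qquad\text{for all }y\in\R .
\end{equation}
If $|y|\ge\beta/2$, the left side is at most $e^{|y|}\le e^{2y^2/\beta}$. If
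$|y|<\beta/2$, then
$\theta(\cosh y-1)\le\theta y^2e^{|y|}/2\le y^2e^{1-\beta/2}/2\le y^2/\beta$. This
proves \eqref{eq:cosh}.

Each point of the $t$th part equals $a_t$ with probability $\theta$. So for all
$\lambda\in\R$,
$$\E e^{\lambda W}=\prod_{t=1}^s\Big(1+\sum_{a\text{ in part }t}\theta(\cosh(\lambda w_a)-1)\Big)
\le\prod_{a\in\F_q}\big(1+\theta(\cosh(\lambda w_a)-1)\big)\le e^{4k\lambda^2/\beta}.$$
Optimizing over $\lambda$ gives $\Pr(|W|>u)\le2e^{-\beta u^2/(16k)}$. Take
$u=4\sqrt{kp/\beta}$.
\end{proof}

\begin{lemma}\label{lem:tail}
With probability $1-O(e^{-p})$ we have $|Z_2|=O(1+\sqrt{p/\beta})$.
\end{lemma}
\begin{proof}
Fix $a_1,\ldots,a_s$. Let $M_t$ be the matrix whose $(i,j)$ entry is
$x_ix_j\cdot\one[h_i(a_t)=h_j(a_t)]$ if $i\ne j$ and $\{i,j\}\not\subseteq H$, and zero
otherwise. Then $Z_2=\xi^TM\xi$, where $M$ is block diagonal with blocks $M_t$. Put
$F_t=\|M_t\|_F^2$. The $F_t$ are $k$-wise independent, and $\E F_t\le1/q$.

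We first bound $\max_tF_t$. Let $\mu_{t,y}=\sum_{i\notin H}x_i^2\cdot\one[h_i(a_t)=y]$
and $u=q^{-1/16}$. The summands are independent and at most $q^{-1/8}$. Since
$e^z\le1+2z$ on $[0,1]$,
$$\E\exp(q^{1/8}\mu_{t,y})\le\prod_{i\notin H}\left(1+2q^{1/8}x_i^2/q\right)\le e^2 .$$
So all of the $\mu_{t,y}$ are at most $u$, except with probability
$q^2e^2\exp(-q^{1/16})=O(e^{-p})$. When they are, for every $t$ we have
$$F_t\le2\sum_ix_i^2\,\mu_{t,h_i(a_t)}\le2u .$$

Next we bound $\sum_tF_t$. Let $Z=\sum_t\min\{F_t/(2u),1\}$ and $\Delta=1/(u\beta)$.
Since $\theta=e^{1-\beta}\le1/\beta$, we have $\nu=\E Z\le\theta/(2u)\le\Delta/2$.
Since $\beta\le\ln(eq)$ and $q$ is large,
$$\frac{k\nu+k^2}{\Delta^2}\le\frac{k^2}{\Delta}\le q^{-1/32}\ln(eq)\le q^{-1/64}.$$
By Theorem~\ref{thm:br}, $Z\le3\Delta/2$ except with probability
$8q^{-k/128}\le8e^{-p}$.

When both events hold, $\|M\|_F^2=2uZ\le3/\beta$ and
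$\|M\|\le\max_t\sqrt{F_t}\le\sqrt2\,q^{-1/32}\le\sqrt2/p$. The signs are independent of
$M$, so Theorem~\ref{thm:hw} completes the proof.
\end{proof}

\begin{theorem}\label{thm:ub}
Let $n\ge3$, $0<\eps<1/2$ and $C\eps^{-2}\ln^3n/\ln^2(1/\eps)\le m\le n$. For every
$d$ there is a random $m\times d$ matrix with
$$O\left(\frac{\ln n}{\eps\sqrt{\ln(m/\ln n)\cdot\ln(\eps^2m/\ln n)}}\right)$$
non-zero entries per column that is an $\eps$-JL matrix for any fixed set of $n$
points with probability $1-O(1/n)$.
\end{theorem}
\begin{proof}
It suffices to preserve each unit vector with failure probability $O(n^{-3})$. We may
use fewer than $m$ rows, since zero rows can be appended. Put
$$B=\eps^2m/\ln n,\qquad\Lambda=\ln(m/\ln n)=\ln B+2\ln(1/\eps),\qquad\kappa=(\ln n)/\Lambda .$$
The hypotheses imply $n\ge1/\eps$, and hence $B\ge C$ and
$1\le\kappa\le\ln n/\ln(1/\eps)$. It follows that $B\ge C\kappa^2$. The target sparsity
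is $O(\Gamma/\eps)$, where $\Gamma=\sqrt{\kappa\ln n/\ln B}\ge\kappa$.

\paragraph{Case 1 ($B\ge\eps^{-1/100}$):} Here $\Lambda\le201\ln B$, so
$\Gamma=\Theta(\ln n/\ln B)$. Apply Theorem~\ref{thm:cohen} with $\delta=n^{-3}$ and
with $\sqrt B$ in place of $B$.

\paragraph{Case 2 ($B<\eps^{-1/100}$):} Here $\eps<C^{-100}$ and
$\Lambda\le3\ln(1/\eps)$. We use the Reed-Solomon construction. Let $p=3\ln n$, and
let $k$ be the least even integer that is at least $1152\kappa$. Let $s$ be the least
power of two that is at least $C_2\Gamma/\eps$, for a constant $C_2\ge1$ chosen below.
Let $q$ be the largest power of two that is at most $m/s$. If $C\ge64C_2^4$, then
$$\frac qs\ge\frac m{2s^2}\ge\frac{B\ln B}{8C_2^2\kappa}\ge\sqrt B .$$
In particular $q\ge s\ge1/\eps$ and $\beta\ge(\ln B)/2$.

We check \eqref{eq:params}. First, $k\ln q\ge1152\kappa\Lambda/3=128p$. Second,
$\kappa\le B<\eps^{-1/100}$ and $p=3\kappa\Lambda$. So $k$ and $p$ are
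$O(\eps^{-1/100}\ln(1/\eps))$, which is at most $q^{1/64}$ when $C$ is large.

By \eqref{eq:error} and Lemmas~\ref{lem:head} and~\ref{lem:tail}, with probability
$1-O(n^{-3})$,
$$\left|\|Ax\|_2^2-1\right|=O\left(\frac{k+\sqrt{kp/\beta}}s\right)=O(\Gamma/s).$$
The implied constant does not depend on $C_2$, so the error is at most $\eps$ once
$C_2$ is large enough.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:ub} together determine the optimal sparsity.

\begin{corollary}\label{cor:tight}
Fix $\gamma>0$, and let $n$ be large enough. If $\eps\le1/128$ and
$C\eps^{-2}\ln^3n/\ln^2(1/\eps)\le m\le n^{1-\gamma}$, then
$$s(n,m,\eps)=\Theta\left(\frac{\log n}{\eps\sqrt{\log(m/\log n)\cdot\log(\eps^2m/\log n)}}\right).$$
In particular, if $n^{-1/2+\gamma}\le\eps\le n^{-\gamma}$ and
$m=\lceil C\gamma^{-2}\eps^{-2}\ln n\rceil$, then
$s(n,m,\eps)=\Theta(\eps^{-1}\sqrt{\log n})$. The implied constants depend only on
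$\gamma$.
\end{corollary}

\begin{remark}
By the second statement, Corollary~\ref{cor:main} becomes false if
$\sqrt{\log(1/\eps)}$ is replaced by any asymptotically smaller function of $\eps$.
So no lower bound of the form $\Omega(\eps^{-1}\log n)$ holds throughout the range of
parameters considered in \cite{NN13}.
\end{remark}

\section{Sparsity Lower Bound for Very Few Rows}\label{sec:few}

Larsen and Nelson \cite{LN16} bounded the number of rows of a JL matrix by adding
Gaussian points to the standard basis and taking a union bound over a net of matrices.
We follow the same outline, using the fact that sparse matrices have a smaller net.
We first need an estimate for a single matrix.

\begin{lemma}\label{lem:ball}
Let $d=2m$, $A\in\R^{m\times d}$ and $M=A^TA-\mathrm{Id}$. Let $g\in\R^d$ have
independent $N(0,1/d)$ coordinates. For every $\eta>0$,
$$\Pr(\|Mg\|_\infty\le\eta)\le e^{-\rho m/2},\qquad\text{where }
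\rho=\Pr\left(|N(0,1)|>2\eta\sqrt d\right).$$
\end{lemma}
\begin{proof}
Let $U\subseteq\R^d$ be a subspace of dimension at most $m/2$, and let $P$ be the
orthogonal projection onto $U^\perp$. On the subspace $U^\perp\cap\ker A$, which has
dimension at least $m/2$, the matrix $MP$ acts as $-\mathrm{Id}$. So
$\|MP\|_F^2\ge m/2=d/4$, and some row of $M$ is at distance at least $1/2$ from $U$.

We can therefore greedily select at least $m/2$ rows of $M$, each at distance at least
$1/2$ from the span of the earlier ones. Conditioned on the inner products of $g$ with
the earlier rows, its inner product with the next row is Gaussian with variance at
least $1/(4d)$. Whatever its mean, it lies in $[-\eta,\eta]$ with probability at most
$1-\rho$.
\end{proof}

\begin{theorem}\label{thm:few}
If $0<\eps\le c$ and $1\le m\le cn$, then $s(n,m,\eps)=\Omega(ne^{-C\eps^2m}/\log n)$.
\end{theorem}
\begin{proof}
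We may assume that $s=s(n,m,\eps)$ is finite. Then \eqref{eq:weak} gives
$m=\Omega(\eps^{-2}\ln(n/m))$, which implies $m\ge2\ln n$ when $c$ is small.

Let $d=2m$ and $N=\lfloor n/2\rfloor$. Let $g_1,\ldots,g_N$ be independent copies of
the vector $g$ in Lemma~\ref{lem:ball}, and set
$X=\{0,e_1,\ldots,e_d,g_1,\ldots,g_N\}$. Then $|X|\le n$. By Gaussian concentration,
$\Pr(\|g_j\|_2>2)\le e^{-d/2}\le n^{-2}$. So with probability at least $1/2$, every
$g_j$ has norm at most $2$.

Suppose this happens, and let $A$ be an $\eps$-JL matrix for $X$ with $m$ rows and
$s$-sparse columns. For all $i$ and $j$,
$$|\ip{Ae_i,Ag_j}-\ip{e_i,g_j}|\le\frac\eps2\left(1+\|g_j\|_2^2+\|e_i-g_j\|_2^2\right)\le7\eps .$$
The entries of $A$ lie in $[-2,2]$. Round each to the nearest multiple of $n^{-4}$ to
obtain $\hat A$. Then $\|A-\hat A\|_F\le n^{-3}$ and $\|A\|_F\le\sqrt n$, so
$\|A^TA-\hat A^T\hat A\|\le n^{-2}$. Hence, with $\eta=7\eps+1/\sqrt d$,
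\begin{equation}\label{eq:rounded}
\|(\hat A^T\hat A-\mathrm{Id})g_j\|_\infty\le\eta\qquad\text{for all }j\in[N].
\end{equation}
The matrix $\hat A$ has $s$-sparse columns, so it belongs to a fixed family of at most
$(m(4n^4+1))^{sd}\le n^{12sm}$ matrices. By Lemma~\ref{lem:ball}, each member of this
family satisfies \eqref{eq:rounded} with probability at most $e^{-\rho mN/2}$. Thus
$$1/2\le n^{12sm}e^{-\rho mN/2},$$
which gives $s=\Omega(\rho n/\log n)$. Finally,
$\rho=\Pr(|N(0,1)|>14\eps\sqrt{2m}+2)=\Omega(e^{-C\eps^2m})$.
\end{proof}

\begin{corollary}
If $m\le cn$, $\eps\le c$ and $m=o(\eps^{-2}\log n)$, then $s(n,m,\eps)\ge n^{1-o(1)}$.
\end{corollary}

\section{Future Directions}\label{sec:future}

Our bounds do not meet for all parameters. The main remaining case is
$m=\Theta(\eps^{-2}\log n)$ with $\eps=n^{-o(1)}$. There we have shown that the optimal
sparsity is $\Omega(\eps^{-1}\log n/\sqrt{\log(1/\eps)})$, while the best upper bound
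is still the $O(\eps^{-1}\log n)$ of \cite{KN14}.

The construction of Section~\ref{sec:ub} does not reach this case because a
Reed-Solomon code cannot be longer than its alphabet, which forces $m\ge s^2$. Any
better upper bound would in particular apply to $\{0,e_1,\ldots,e_n\}$, so we pose the
question for that set first. Let $n$ tend to infinity, and then let $\eps$ tend to
zero. Are there $n$ unit vectors in dimension $O(\eps^{-2}\log n)$, each with
$o(\eps^{-1}\log n)$ non-zero entries, whose pairwise inner products are at most
$\eps$ in magnitude? A negative answer would show that the Kane-Nelson bound is
optimal when $n$ is very large compared to $1/\eps$, although by
Corollary~\ref{cor:tight} it is not optimal when $1/\eps$ is a small power of $n$.

\end{document}
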